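\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\score}{sc}

\title{\bfseries No Subexponential Relaxation Approximates Vertex Cover within a Factor $2-\eps$, and the Best Gap of a Small Linear Program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

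\begin{abstract}
Bazzi, Fiorini, Pokutta and Svensson proved that linear programming (LP) relaxations of vertex cover of size $n^{o(\log n/\log\log n)}$ have integrality gap $2-o(1)$. Later work of Kothari, Meka and Raghavendra shows that gap $2-\eps$ requires size $2^{n^{\delta}}$ for some $\delta(\eps)>0$.

We make this theorem tight in two directions. First, gap $2-\eps$ requires size $2^{\Omega(n)}$, even for semidefinite (SDP) relaxations. The same holds for gap $q-\eps$ on $q$-uniform hypergraphs and for any constant gap for independent set. Second, the best gap that LPs of polynomial size can guarantee is $2-\Theta(\log\log n/\log n)$, the order attained by the odd cycle inequalities. Both results are unconditional.
\end{abstract}

{\small\textbf{Keywords:} Extended formulations, High-dimensional expanders, Integrality gaps, Vertex cover.}

\section{Introduction}

Given a graph $G=(V,E)$ on $n$ vertices and costs $c\in\R_+^V$, the \textsc{vertex cover} problem asks for a cheapest set of vertices meeting every edge. The relaxation
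\begin{equation}\label{eq:basic}
\min\{c\cdot x \mid x_u+x_v\ge1\ \ \forall uv\in E,\ \ x\ge0\}
\end{equation}
loses a factor of at most $2$. The odd cycle inequalities, which have a description of size $O(n^3)$, lower this to $2-\Omega(\log\log n/\log n)$ \cite{BE,MS}. At the other extreme, the LP with one variable per cover is exact and has size at most $2^n$.

Bazzi, Fiorini, Pokutta and Svensson \cite{BFPS} showed that, on suitable graphs, every LP relaxation of size $n^{o(\log n/\log\log n)}$ has gap $2-o(1)$. This leaves two questions. How large must a relaxation be to reach gap $2-\eps$? And how large can the $o(1)$ term be at polynomial size? We show that the two constructions above give the right answers, up to constant factors in the exponent and in the $o(1)$ term respectively.

\subsection*{Contribution}

We use the model of \cite{BFPS,BPZ}. A \emph{relaxation of size $s$} on a fixed graph or hypergraph consists of the following.
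\begin{description}
\item[Feasible region:] A set $\{y\mid A_0+\sum_iy_iA_i\succeq0\}$, where the $A_i$ are symmetric $s\times s$ matrices. It is an LP relaxation if they are diagonal.
\item[Solutions:] A feasible point $y^U$ for each vertex cover $U$.
\item[Objectives:] An affine function $f_c$ for each $c\in\R_+^V$, with $f_c(y^U)=c(U)$ for all $U$.
\end{description}
Its \emph{gap} is at most $\rho$ if $\OPT(c)\le\rho\inf f_c$ for all $c$, the infimum being over the feasible region. For \textsc{independent set} the condition is $\sup f_c\le\rho\OPT(c)$. Our lower bounds use only $0/1$ costs.

\begin{theorem}\label{thm:size}
For every $q\ge2$ and $\eps\in(0,1)$ there is $K\le\exp\exp((q/\eps)^{O(1)})$ such that, for every $n\ge K$, some $n$-vertex $q$-uniform hypergraph has the following properties.
(i) Every SDP relaxation of \textsc{vertex cover} with gap at most $q-\eps$ has size at least $2^{n/K}$.
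(ii) If $q=2$, so does every SDP relaxation of \textsc{independent set} with gap at most $1/\eps$.
\end{theorem}

\begin{theorem}\label{thm:gap}
There are constants $C_1,C_2>0$ such that the following hold for all large $n$.
(i) There is an $n$-vertex graph on which, for every $r\ge1$, every LP relaxation of \textsc{vertex cover} of size at most $n^r$ has gap at least
\[2-C_1r^2\,\frac{\log\log n}{\log n}.\]
(ii) Every $n$-vertex graph has an LP relaxation of size $O(n^3)$ with gap at most $2-C_2\log\log n/\log n$.
\end{theorem}

Part (ii) of Theorem~\ref{thm:gap} is the classical bound of \cite{BE,MS}; part (i) is new. Karakostas's polynomial-size SDP \cite{Kar} has gap $2-\Omega(1/\sqrt{\log n})$ on $0/1$ costs. So part (i) also separates small LPs from small SDPs for \textsc{vertex cover}.

\subsection*{Related work}

The proof in \cite{BFPS} starts from the Sherali--Adams gaps of Charikar, Makarychev and Makarychev \cite{CMM} and applies the theorem of Chan, Lee, Raghavendra and Steurer \cite{CLRS}. Using the lifting theorem of Kothari, Meka and Raghavendra \cite{KMR} instead gives size $2^{n^{\delta(\eps)}}$ for LPs with gap $2-\eps$, the strongest earlier bound that we know. For exact LP formulations, G\"o\"os, Jain and Watson \cite{GJW} proved $2^{\Omega(n/\log n)}$.

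Size bounds for SDP approximations go back to Lee, Raghavendra and Steurer \cite{LRS}. Kothari and Lin \cite{KL} recently obtained $2^{\Omega(n/\log^2n)}$ for Max 3-XOR and related problems. Exponential bounds for semidefinite formulations also appear in \cite{OAIm,BI}; we have not seen the full text of these two papers. Our lifting step follows the plan of \cite{KL}, which is to add noise to a factor and then factor it again with small high-degree part. We prove the version that we need, which has no logarithmic loss.

\textsc{Vertex cover} is now known to be NP-hard to approximate within $2-\eps$ \cite{OAIv}. From that work comes the idea of measuring weights by their largest sum over compatible labels, and of decoding the gradient of a Lipschitz function built from an independent set. We use none of its results. Our task is to keep the instance of linear size, which we do with a bounded-degree high-dimensional expander. The descent through its faces resembles the ``fat faces'' argument of Evra and Kaufman \cite{EK}.

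The proof of Theorem~\ref{thm:gap} uses the host graph idea of \cite{BPZ,BFPS} and the junta decomposition of \cite{CLRS}. Its separating functional is a form of pseudo-calibration \cite{BHK}, which Brown-Cohen and Raghavendra \cite{BR} applied to extended formulations.

\subsection*{Outline}

Section~\ref{sec:gap} builds a sum-of-squares gap instance of linear size. Section~\ref{sec:sdp} turns it into Theorem~\ref{thm:size}. Section~\ref{sec:lp}, which is independent of these two, proves Theorem~\ref{thm:gap}(i). Section~\ref{sec:upper} contains the matching upper bound.

\section{Preliminaries}

\subsection{Factorizations and pseudo-expectations}

\begin{lemma}[\cite{Yan,BPZ}]\label{lem:fact}
Fix a relaxation of size $s$, and numbers $\theta_c\le\inf f_c$ for $c$ in some set of cost vectors. There are positive semidefinite (psd) matrices $A_U,B_c$ of order at most $s+1$, diagonal in the LP case, with $c(U)-\theta_c=\Tr(A_UB_c)$. For \textsc{independent set} the same holds for $\theta_c-c(I)$ when $\theta_c\ge\sup f_c$.
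\end{lemma}

Logarithms are binary, and matrix norms are Frobenius norms. On $\{\pm1\}^N$ we write $\chi_T(z)=\prod_{i\in T}z_i$, and $T_\rho$ is the noise operator $\chi_T\mapsto\rho^{|T|}\chi_T$. We use hypercontractivity: $\|f\|_p\le(p-1)^{D/2}\|f\|_2$ if $p\ge2$ and $\deg f\le D$ \cite{OD}.

A \emph{pseudo-expectation of degree $2D$} is a linear functional $\pE$ on the functions on $\{\pm1\}^N$ such that $\pE1=1$, $\pE f^2\ge0$ whenever $\deg f\le D$, and $|\pE\chi_T|\le1$ for all $T$. On the functions of any fixed $D$ coordinates it is a true expectation.

\subsection{High-dimensional expanders}

Two random variables have \emph{correlation at most $\lambda$} if the correlation coefficient of any real function of the first with any real function of the second is at most $\lambda$.

\begin{theorem}[Kaufman and Oppenheim \cite{KO}; see \cite{HS}]\label{thm:hdx}
For $p\ge3$ and $\lambda\in(0,1)$ there is $K_1\le(p/\lambda)^{O(p^3)}$ such that, for every $n'\ge K_1$, there is a set of \emph{faces} $\cX\subseteq V_1\times\dots\times V_p$ with $n'/K_1\le|\cX|\le n'$ and these properties.
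\begin{enumerate}
\item The $V_i$ have equal size, and every vertex lies in at least one and at most $K_1$ faces. The automorphisms that preserve each $V_i$ act transitively on $\cX$.
\item In a uniformly random face, conditioned on the values of any set of coordinates, any two other coordinates have correlation at most $\lambda$.
\end{enumerate}
\end{theorem}

These are the coset complexes on $\mathrm{SL}_p(\F_\kappa[t]/(t^s))$, $s>p$. The cited papers bound the second eigenvalue of every link by $1/(\sqrt\kappa-p+2)$. Testing this on a function supported on two of the $V_i$ gives property 2 at the cost of a factor $p$. Raising $s$ by one multiplies $|\cX|$ by $\kappa^{p^2-1}$.

\section{Sum-of-Squares Integrality Gap for Intersecting Events}\label{sec:gap}

\begin{theorem}\label{thm:events}
For $q\ge2$ and $0<\delta\le1/16$ there are $k\le\exp((q/\delta)^{O(1)})$ and $K_0\le\exp\exp((q/\delta)^{O(1)})$ such that the following holds for all $n_0\ge K_0$. There are events $E_1,\dots,E_m\subseteq\{\pm1\}^N$, each depending on at most $k$ coordinates, with $N\le n_0$ and $q/\delta\le m\le n_0$, and an integer $D\ge\max(k,n_0/K_0)$, such that:
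\begin{enumerate}
\item Completeness: some pseudo-expectation of degree $2D$ has $\frac1m\sum_i\pE\,1_{E_i}\ge1-1/q-\delta$.
\item Soundness: if $I\subseteq[m]$ and any $q$ of the events $E_i$, $i\in I$, repetitions allowed, have a common point, then $|I|\le\delta m$.
\end{enumerate}
\end{theorem}

Throughout this section,
\[
\beta=\frac{\delta^3}{2^{13}q^3},\quad d=\Big\lceil\frac4{\beta^3}\Big\rceil,\quad t=\frac{\delta\sqrt d}{8q},\quad \theta=\frac1{\lceil8d^2/\beta\rceil},\quad L=\theta^{-d},\quad\lambda=\frac\beta{48d^2L}.
\]
Take $\cX$ from Theorem~\ref{thm:hdx} with $p=d+2$, and with $|\cX|$ large compared to a fixed polynomial in $K_1$. We write faces as $\tau=(u,v,a_1,\dots,a_d)$ and call the vertices $a_j$ \emph{atoms}.

\subsection{A system of linear equations}

The pairs $uv$ that begin a face form a $\Delta$-regular bipartite graph $\Gamma$ with $n_1$ vertices on each side, where $\Delta\le K_1$. A random face gives a uniformly random edge. By property 2,
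\begin{equation}\label{eq:mix}
e(A,B)\le\Delta|A||B|/n_1+\lambda\Delta\sqrt{|A||B|}\qquad(A\subseteq V_1,\ B\subseteq V_2).
\end{equation}
Applied to one edge, this gives $\lambda\Delta\ge1/2$. So $h=\lceil4\lambda\Delta\rceil$ satisfies $h\le6\lambda\Delta\le\beta\Delta/(8L)$.

Let $\F$ be a field whose size $Q$ is the least power of two above $\max(K_1,2^{4/\beta}L^4)$. Each vertex $u$ of $\Gamma$ has an unknown polynomial $z_u$ over $\F$ of degree less than $h$, and assigns distinct points $\pi_{u,e}\in\F$ to its edges. The $N=2n_1h\log Q$ coefficient bits, written as signs, are our coordinates. Each edge $e=uv$ carries the equation
\begin{equation}\label{eq:lin}
z_u(\pi_{u,e})+z_v(\pi_{v,e})=b_e.
\end{equation}

\begin{lemma}\label{lem:lists}
The $b_e$ can be chosen so that, however we give each vertex a list of at most $L$ polynomials, less than a $\beta/2$ fraction of the equations are satisfied by some pair of listed polynomials.
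\end{lemma}
\begin{proof}
Choose the $b_e$ independently and uniformly. Padding the lists to length $L$, there are at most $Q^{2hLn_1}\le Q^{\beta\Delta n_1/4}$ list systems. There are $2^{\Delta n_1}$ sets of edges. For fixed lists, each equation is satisfied with probability at most $L^2/Q$, independently. The failure probability is thus at most $(2^{2/\beta}L^2/\sqrt Q)^{\beta\Delta n_1/2}<1$.
\end{proof}

Fix such $b_e$. The next lemma is the argument of Grigoriev and Schoenebeck \cite{Gri,Sch}.

\begin{lemma}\label{lem:sos}
Let $D=\lfloor n_1/(48h\Delta)\rfloor$. There is a pseudo-expectation of degree $2D$ that gives value $1$ to the indicator of each equation \eqref{eq:lin}.
\end{lemma}
\begin{proof}
For $c\in\F^{E(\Gamma)}$, multiply equation $e$ by $c_e$, add, and take the trace to $\F_2$. The result is an equation $\chi_{T(c)}(z)=\zeta(c)$, where $T(c+c')=T(c)\triangle T(c')$ and $\zeta(c+c')=\zeta(c)\zeta(c')$. Let $|c|$ be the size of the support of $c$, and let $R_0=n_1/(4\Delta)$. We claim that
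\begin{equation}\label{eq:exp}
|c|\le R_0\quad\Longrightarrow\quad|T(c)|\ge|c|/(2h).
\end{equation}
On each side, at most $|c|/h$ vertices meet more than $h$ edges of the support. By \eqref{eq:mix}, at most $|c|/2$ edges join two such vertices. Hence at least $|c|/(2h)$ vertices meet between $1$ and $h$ edges of the support. Each of them contributes a bit to $T(c)$, because the values of $z_u$ at $h$ distinct points are unconstrained. This proves \eqref{eq:exp}.

Call $c$ \emph{short} if $|c|\le R_0/3$. Put $\pE\chi_{T(c)}=\zeta(c)$ for short $c$, and $\pE\chi_T=0$ for all other $T$. By \eqref{eq:exp}, this is well defined, and $c$ is short whenever $|c|\le R_0$ and $|T(c)|\le2D$. So $\pE\chi_S\chi_{S'}\ne0$ is an equivalence relation on sets of size at most $D$. In the class of $S_0$ we have $\pE\chi_S\chi_{S'}=(\pE\chi_S\chi_{S_0})(\pE\chi_{S'}\chi_{S_0})$. The moment matrix is therefore block diagonal with psd blocks. Finally, the indicator of equation $e$ is the average of $\zeta(c)\chi_{T(c)}$ over the $c$ supported on $e$, and these are short.
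\end{proof}

\subsection{The events}

For an atom $a$, let $V(a)$ be the set of vertices of $\Gamma$ that share a face with $a$. A \emph{label} of $a$ is an assignment of polynomials to $V(a)$ that satisfies all equations inside $V(a)$. It has at most $R=2K_1^2\log Q$ bits. Using random sign vectors, give the labels of each atom unit vectors $\phi(\ell)\in\R^B$, with $B=O(R/\beta^4)$ and $|\langle\phi(\ell),\phi(\ell')\rangle|\le\beta^2/2$ for $\ell\ne\ell'$.

Let $\gamma=(\gamma_{j,i})_{j\in[d],\,i\in\Z_q}$ consist of independent standard Gaussian vectors in $\R^B$. Cut $\R$ into $w$ intervals of equal Gaussian measure. Their products cut the space of $\gamma$ into \emph{cells} of equal measure. Only $2+O(\sqrt{\log w})\,dB/t$ of the intervals are longer than $t/(dB)$. So for some $w=(qdB)^{O(1)}$, all but a $\delta/2$ fraction of the cells are \emph{narrow}, meaning that no side exceeds $t/(dB)$.

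There is one event $E_{\tau,C}$ for each face $\tau$ and cell $C$. It contains $z$ if the restriction $\ell_j$ of $z$ to $V(a_j)$ is a label for every $j$, and
\begin{equation}\label{eq:event}
\max_{i\in\Z_q}S_i>S_0+t\quad\text{for all }\gamma\in C,\qquad\text{where } S_i=\sum_{j=1}^d\sin\langle\gamma_{j,i},\phi(\ell_j)\rangle.
\end{equation}

The events depend on at most $k=dR$ bits. The numbers $K_1$, $k$ and $B$ are at most $\exp((q/\delta)^{O(1)})$, and the number of cells is $w^{dqB}$. Put $n'=\lfloor n_0/\max(w^{dqB},R)\rfloor$ in Theorem~\ref{thm:hdx}. Since $|\cX|/K_1\le n_1\le|\cX|$, the size conditions of Theorem~\ref{thm:events} hold for a doubly exponential $K_0$.

\subsection{Completeness}

Fix $\tau$. On the bits read by its events, $\pE$ is a true expectation under which every $\ell_j$ is a label. Fix these labels. The $S_i$ are then independent and identically distributed, so $S_0$ is the strict maximum with probability at most $1/q$.

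For $i\ne0$, the difference $S_i-S_0$ is a sum of $d$ independent symmetric terms, bounded by $2$ and of variance $1-e^{-2}$. The Berry--Esseen theorem gives
\[\Pr[0\le S_i-S_0\le3t]\le(2t+3)/\sqrt d\le\delta/(2q).\]
Hence $\max_iS_i>S_0+3t$ with probability at least $1-1/q-\delta/2$. Each $S_i$ varies by at most $t$ on a narrow cell. So \eqref{eq:event} holds for at least a $1-1/q-\delta$ fraction of the cells.

\subsection{Soundness}

Suppose that $I$ contains more than a $\delta$ fraction of the pairs $(\tau,C)$, and that any $q$ of its events intersect. We construct lists that contradict Lemma~\ref{lem:lists}.

\paragraph{A Lipschitz function.}
A set $P$ of pairs (atom, label) is \emph{compatible} if its labels agree wherever their domains overlap. In particular it has at most one label per atom. For a real vector $g$ indexed by triples $(i,a,\ell)$, define
\[g[i,P]=\sum_{(a,\ell)\in P}g(i,a,\ell),\qquad\|g\|_*=\max_{i\in\Z_q,\ P\text{ compatible}}|g[i,P]|.\]
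This is a norm. For $J\subseteq[d]$, let $g_J(\tau,\gamma)$ have the entry $\sin\langle\gamma_{j,i},\phi(\ell)\rangle$ at $(i,a_j,\ell)$ for $j\in J$, and zeros elsewhere. Put
\[\cG=\{g_{[d]}(\tau,\gamma)\mid(\tau,C)\in I,\ \gamma\in C\},\qquad f_J=\inf_{g\in\cG}\|g_J(\tau,\gamma)-g\|_*,\qquad f=f_{[d]}.\]
Write $Z_j=(a_j,\gamma_j)$, where $\gamma_j=(\gamma_{j,i})_i$. Then $f_J$ depends only on $(Z_j)_{j\in J}$, and $|f-f_{[d]\setminus\{r\}}|\le1$ for every $r$.

\begin{claim}\label{cl:var}
$\E_\tau\Var_\gamma f\ge8\beta d$.
\end{claim}
\begin{proof}
For $i\in\Z_q$, let $g^{+i}(i',a,\ell)=g(i+i',a,\ell)$. We show that each $g\in\cG$ has a shift at distance at least $t/2$ from $\cG$. Otherwise there are $g_0,\dots,g_{q-1}\in\cG$ with $\|g^{+i}-g_i\|_*<t/2$. Take a common point $z$ of their events. The labels that $z$ gives to the atoms of their faces form a compatible set $P$. Choose $i$ to maximize $g[i,P]$. Then $g_i[i',P]<g_i[0,P]+t$ for all $i'$, contrary to \eqref{eq:event}.

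Shifting $g_{[d]}(\tau,\gamma)$ amounts to a measure-preserving shift $\gamma^{+i}$ of $\gamma$. Hence
\[\delta t^2/4\le\sum_i\E\big(f(\tau,\gamma)-f(\tau,\gamma^{+i})\big)^2\le4q\E_\tau\Var_\gamma f.\]
The claim follows because $\delta t^2/(16q)=8\beta d$.
\end{proof}

\paragraph{Its gradient.}
Let $U_\rho$ be the Gaussian noise operator with $\rho^2=1-\beta$. Define $X^J=\nabla_\gamma U_\rho f_J$ and $X=X^{[d]}$. The \emph{score} of a label $\ell$ under a block $Y_j=(Y_{j,i})_i$ is $\score(Y_j,\ell)=\max_i|\langle Y_{j,i},\phi(\ell)\rangle|$.

The distance to $\cG$ is $1$-Lipschitz for $\|\cdot\|_*$. Therefore, for almost every $\gamma$ and every direction $Y$,
\begin{equation}\label{eq:grad}
\langle\nabla f_J,Y\rangle\le\max_{P\text{ compatible}}\ \sum_{j\in J}\ \sum_{\ell:(a_j,\ell)\in P}\score(Y_j,\ell).
\end{equation}
Since $X^J$ is $\rho$ times an average of such gradients, it obeys the same inequality. In particular, every block of $\nabla f_J$ and of $X^J$ has norm at most $1$.

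At most $2/\beta^2$ labels have score at least $\beta$ under $X^J_j$. Indeed, if $\nu$ labels do, add their witnessing unit vectors with suitable signs. Cauchy--Schwarz gives $(\nu\beta)^2\le\nu+\nu^2\beta^2/2$.

For $l\ge1$ we have $1\le l\rho^{2l}+l\beta$. Applying this to the degree-$l$ Hermite components of $f$ gives
\[\Var_\gamma f\le\E_\gamma\|X\|^2+\beta\E_\gamma\|\nabla f\|^2\le\E_\gamma\|X\|^2+\beta d.\]
Call $(\tau,\gamma)$ \emph{good} if $\|X\|^2\ge4\beta d$. By Claim~\ref{cl:var} and $\|X\|^2\le d$, this has probability at least $\beta$. For a good pair, \eqref{eq:grad} with $Y=X$ yields a compatible set $P$ of labels of some of $a_1,\dots,a_d$, with total score at least $4\beta d$ under $X$. Choose $P$ as a function of $Z_1,\dots,Z_d$. Every $V(a_j)$ contains $u$ and $v$. So all labels in $P$ give them the same polynomials $y_u,y_v$, and these satisfy the equation of $uv$.

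For $r\in[d]$, define a list $\Lambda'_r$, which depends only on $u$ and $(Z_j)_{j\ne r}$. It contains a polynomial $y$ if at least $2\beta d$ indices $j\ne r$ have a label $\ell$ of $a_j$ with $\ell(u)=y$ and $\score(X_j^{[d]\setminus\{r\}},\ell)\ge\beta$.

\begin{claim}\label{cl:stable}
For every $r$ we have $|\Lambda'_r|\le d$, and $y_u\in\Lambda'_r$ whenever $(\tau,\gamma)$ is good.
\end{claim}
\begin{proof}
Counting labels gives $|\Lambda'_r|\le(2d/\beta^2)/(2\beta d)\le d$.

Let $\psi$ be $f-f_{[d]\setminus\{r\}}$ after applying the noise in block $r$, viewed as a function of the other blocks. Then $|\psi|\le1$, and $(X_j-X_j^{[d]\setminus\{r\}})_{j\ne r}=\nabla U_\rho\psi$. Gaussian integration by parts gives $\|\nabla U_\rho\psi\|\le1/\sqrt\beta$. Passing from $X$ to $X^{[d]\setminus\{r\}}$ thus lowers the total score of $P$ by at most $1+\sqrt{d/\beta}\le\beta d$. A total of at least $3\beta d$ remains. Scores are at most $1$, so at least $2\beta d$ labels of $P$ still have score at least $\beta$.
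\end{proof}

\paragraph{Removing the atoms.}
Conditioned on $u$ and $Z_{<r}$, the variables $Z_r$ and $Z_{>r}$ have correlation at most $\lambda\sqrt d$. The Gaussians are independent of everything else, so it suffices to check this for the atoms. Take a function of $a_r$ with variance $1$ and reveal $a_{r+1},\dots,a_d$ in turn. By property 2 of Theorem~\ref{thm:hdx}, each increment of its conditional expectation has second moment at most $\lambda^2$.

Let $\Lambda_d=\{y_u\}$ if $(\tau,\gamma)$ is good, and $\Lambda_d=\emptyset$ otherwise. For $r=d,\dots,1$, define
\[\Lambda_{r-1}=\{y\mid\Pr[y\in\Lambda_r\mid u,Z_{<r}]\ge\theta\}.\]
Then $\Lambda_r$ depends only on $(u,Z_{\le r})$, and $|\Lambda_r|\le\theta^{r-d}\le L$.

Condition on $(u,Z_{<r})$, and let $p_y$ and $p'_y$ be the probabilities that $y\in\Lambda_r$ and $y\in\Lambda'_r$. The first event depends on $Z_r$ and the second on $Z_{>r}$. By Claim~\ref{cl:stable},
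\[
\Pr[\text{good and }y_u\in\Lambda_r\setminus\Lambda_{r-1}]\le\sum_{y:\,p_y<\theta}\Big(p_yp'_y+\lambda\sqrt{d\,p_yp'_y}\Big)\le\theta d+\lambda d\sqrt L\le\frac\beta{4d}.
\]
Summing over $r$, the probability that the pair is good and $y_u\notin\Lambda_0$ is at most $\beta/4$. The list $\Lambda_0$ depends on $u$ alone, and the same construction gives a list for each $v$. These lists have size at most $L$ and satisfy at least a $\beta/2$ fraction of the equations. This contradicts Lemma~\ref{lem:lists} and proves Theorem~\ref{thm:events}.\qed

\section{SDP-Hardness of Vertex Cover and Independent Set}\label{sec:sdp}

\subsection{From degree to size}

\begin{lemma}\label{lem:bit}
Let $\mu\ge1$, and suppose that $W_0+W_1$ and $W_0-W_1$ are psd. There is a psd block matrix $W'=(W'_{ab})_{a,b\in\{0,1\}}$ such that
\[W_0+zW_1=\sum_{a,b}(z/\sqrt\mu)^{a+b}\,W'_{ab}\quad(z=\pm1),\qquad\|W'\|^2\le\|W_0\|^2+\mu^2\|W_1\|^2.\]
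\end{lemma}
\begin{proof}
Write $(W_0\pm W_1)^{1/2}=P_0\pm P_1$. Then $W_0=P_0^2+P_1^2$ and $W_1=P_0P_1+P_1P_0$. Put $W'_{ab}=\mu^{(a+b)/2}P_aP_b$. This matrix is psd, satisfies the identity, and has
\[\|W'\|^2=\|P_0^2+\mu P_1^2\|^2=\|W_0\|^2+2(\mu-1)\Tr(P_0^2P_1^2)+(\mu^2-1)\Tr P_1^4.\]
Since $P_0\succeq0$, we have $\|W_1\|^2=2\Tr(P_0^2P_1^2)+2\Tr(P_0P_1P_0P_1)\ge2\Tr(P_0^2P_1^2)$. In an eigenbasis of $P_1$, the conditions $P_0\pm P_1\succeq0$ give $(P_0^2)_{ii}\ge(P_0)_{ii}^2\ge(P_1)_{ii}^2$. So $\Tr P_1^4\le\Tr(P_0^2P_1^2)$. To finish, note that $\mu-1+(\mu^2-1)/2\le\mu^2$.
\end{proof}

For $x\in(\{\pm1\}^b)^N$ and $y\in[b]^N$, write $x_y=(x_{1,y_1},\dots,x_{N,y_N})$.

\begin{theorem}\label{thm:lift}
Let $\pE$ be a pseudo-expectation of degree $2D$ on $\{\pm1\}^N$. Let $\eta\in(0,1)$, $\mu\ge\max(1,17N/D)$ and $b\ge\mu^2/\eta$. If $f\le1$ and $f(x_y)=\Tr(A_xB_y)$ for psd matrices of order $s$, then $\pE\,T_{1-\eta}f\ge-2s\,2^{-D}$.
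\end{theorem}
\begin{proof}
We first rescale the factors, as in \cite{BDP}. Restrict to the span of the ranges of the $A_x$. Change basis so that the identity maximizes the determinant on their convex hull. First-order optimality gives $\Tr A_x\le s$, and $f\le1$ gives $\Tr B_y\le1$. So $\|A_x\|\le s$ and $\|B_y\|\le1$.

Put $z=x_y$, and let $\omega_j$ be the bits of $x_j$ other than $z_j$. Let $T^{(j)}$ be the operator $T_{1-\eta}$ on the block $x_j$. For $i=0,\dots,N$ we construct a psd matrix $W^{(i)}$, with blocks indexed by $S,T\subseteq[i]$ and depending only on $(y_{\le i},\omega_{\le i},x_{>i})$, such that
\begin{equation}\label{eq:ind}
T^{(1)}\cdots T^{(i)}A_x=\sum_{S,T\subseteq[i]}\mu^{-(|S|+|T|)/2}\chi_S(z)\chi_T(z)W^{(i)}_{S,T},\qquad\E\|W^{(i)}\|^2\le s^2.
\end{equation}
Start with $W^{(0)}=A_x$. For step $i$, view $W=W^{(i-1)}$ as a function of $x_i$. The matrix $T^{(i)}W$ is psd. For fixed $(y_i,\omega_i)$ it has the form $W_0+z_iW_1$, and we let $W^{(i)}$ be the matrix of Lemma~\ref{lem:bit}. The identity in \eqref{eq:ind} follows by linearity. By Parseval's identity,
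\[\E_{y_i,\omega_i}\|W^{(i)}\|^2\le\sum_{J\subseteq[b]}(1-\eta)^{2|J|}\Big(1+\frac{\mu^2|J|}b\Big)\|\widehat W(J)\|^2\le\E_{x_i}\|W\|^2.\]
This completes the induction.

Fix $(y,\omega)$ with $\|W^{(N)}\|\le s$, and pair \eqref{eq:ind} with $B_y$. We obtain
\[T_{1-\eta}f=\sum_{S,T}\mu^{-(|S|+|T|)/2}\,\Tr\big(W^{(N)}_{S,T}B_y\big)\,\chi_S\chi_T,\]
and the matrix of coefficients is psd. The terms with $|S|,|T|\le D$ thus have nonnegative total pseudo-expectation. By Cauchy--Schwarz, the others contribute at most $s\sqrt\Sigma$ in absolute value, where
\[\Sigma=\sum_{\max(|S|,|T|)>D}\mu^{-|S|-|T|}\le2\cdot16^{-D}(1+16/\mu)^N(1+1/\mu)^N\le2(e/16)^D\le2\cdot4^{-D}.\qedhere\]
\end{proof}

\subsection{Hardness for vertex cover and independent set}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Let $\delta=\eps/(4q^2)$, and take $k,K_0$ from Theorem~\ref{thm:events}. Put $\eta=\delta/k$, $\mu=17K_0$, $b=\lceil\mu^2/\eta\rceil$ and $n_0=\lfloor n/b^k\rfloor$. Take the events for this $n_0$, and let $J_i$ be the set of coordinates read by $E_i$.

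The \emph{host hypergraph} has a vertex for each pair $(i,y|_{J_i})$, standing for the event $\{x\mid x_y\in E_i\}$. A set of $q$ vertices is a hyperedge if their events have no common point. There are at most $mb^k\le n$ vertices, and we add isolated ones to reach $n$.

For each $x$, the vertices whose events contain $x$ form an independent set $I_x$. Let $U_x$ be its complement. For each $y$, let $c_y$ be the indicator of the $m$ vertices $(i,y|_{J_i})$. The map $x\mapsto x_y$ is onto, so by soundness an independent set contains at most $\max(q-1,\delta m)=\delta m$ of them. With $\val=\frac1m\sum_i1_{E_i}$, we have $c_y(I_x)=m\val(x_y)$.

Pointwise, $T_{1-\eta}1_{E_i}\ge(1-\eta)^k1_{E_i}\ge(1-\delta)1_{E_i}$. Both sides depend on at most $k\le D$ coordinates, so $\pE\,T_{1-\eta}\val\ge1-1/q-2\delta$.

Suppose that a relaxation of size $s$ has gap at most $q-\eps$. Then $\inf f_{c_y}\ge(1-\delta)m/(q-\eps)$. By Lemma~\ref{lem:fact}, the function $f=1-\val-(1-\delta)/(q-\eps)$ has a factorization of order $s+1$ as in Theorem~\ref{thm:lift}. Moreover,
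\[\pE\,T_{1-\eta}f\le\frac1q+2\delta-(1-\delta)\Big(\frac1q+\frac\eps{q^2}\Big)\le3\delta-\frac\eps{q^2}=-\delta.\]
Hence $s+1\ge\delta2^{D-1}$, where $D\ge n_0/K_0$. This gives (i) with $K=O(K_0b^k\log(1/\delta))$.

For (ii), a gap of at most $1/\eps$ gives $\sup f_{c_y}\le\delta m/\eps=m/16$. The same argument applies to $f=1/16-\val$.
\end{proof}

\section{LP-Hardness at Polynomial Size}\label{sec:lp}

We now prove Theorem~\ref{thm:gap}(i), with fresh notation. Take a prime $M\in[n^{2/5},2n^{2/5}]$, and put
\[k=\lceil\log\log M\rceil,\qquad\Delta=k2^k,\qquad\ell=\Big\lfloor\frac{\log M}{20\log(k\Delta)}\Big\rfloor=\Theta\Big(\frac{\log n}{\log\log n}\Big).\]
We may assume that $r$ is an integer and $r\le\sqrt{\log M}$, as the bound is otherwise vacuous. Let $Q=320r^2$.

\subsection{The host graph and a random instance}

There are $kM$ variables, indexed by $[k]\times\F_M$. A \emph{line} is one of the $M^2$ sets $\{(j,\alpha+\alpha'j)\mid j\in[k]\}$. Two variables lie on at most one common line.

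The host graph has a vertex $(e,s)$ for every line $e$ and every $s\in\{\pm1\}^e$. Two vertices are adjacent if they disagree on a variable. We add isolated vertices to reach $n$. The graph does not depend on $r$. An assignment $z$ gives the cover $U_z$ consisting of the $(e,s)$ with $z|_e\ne s$.

A \emph{path} is a sequence $v_0,e_1,v_1,\dots,e_i,v_i$ of distinct variables and distinct lines with $v_{j-1},v_j\in e_j$. It is determined by its variables. A \emph{cycle} is defined in the same way, with $v_0=v_i$ and $i\ge2$.

Select each line independently with probability $\Delta/M$, and give it uniformly random signs $s_e\in\{\pm1\}^e$. Delete all lines on selected cycles with at most $2\ell$ lines, and call the result $H$. Let $\val_H(z)$ be the fraction of $e\in H$ with $z|_e=\pm s_e$. Call $H$ \emph{good} if $|H|\ge\Delta M/2$ and $\val_H\le24/\ell$ everywhere.

The instance $H$ is good with probability $1-o(1)$. Indeed, the expected number of selected cycles with $i$ lines is at most $(k\Delta)^i$, so only $O(\ell^2M^{1/10})$ lines are deleted on average. A fixed $z$ satisfies $2kM$ selected lines on average, and more than $12kM$ with probability at most $2^{-12kM}$. A union bound over $z$ gives $\val_H\le24\cdot2^{-k}\le24/\ell$.

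Let $c_H$ be the indicator of the vertices $(e,\pm s_e)$, $e\in H$. The partial assignments in an independent set extend to a common $z$. So for good $H$,
\begin{equation}\label{eq:cost}
c_H(U_z)=|H|(2-\val_H(z)),\qquad\OPT(c_H)\ge|H|(2-24/\ell).
\end{equation}

\subsection{A separating functional}

Put $\varphi(i)=\max(0,1-i/\ell)^Q$ and
\[\psi_e(z)=2^{k-1}1[z|_e=\pm s_e]-1=\sum_{\emptyset\ne T\subseteq e,\ |T|\text{ even}}\chi_T(s_e)\chi_T(z).\]
Define
\[\cL_H(g)=\E_z\Big[g(z)\sum_{\Gamma\subseteq H}\varphi(|\Gamma|)\prod_{e\in\Gamma}\psi_e(z)\Big].\]

A \emph{join} is a set $\Gamma\subseteq H$ of fewer than $\ell$ lines, with a nonempty even subset $T_e\subseteq e$ for each $e\in\Gamma$. Its \emph{boundary} is the symmetric difference of the $T_e$, and its \emph{sign} is $\prod_e\chi_{T_e}(s_e)$. Connecting each $e$ to the variables of $T_e$ gives a forest whose leaves lie in the boundary. The same is true of the line-by-line symmetric difference of two joins, so distinct joins have distinct boundaries.

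Hence $\cL_H(\chi_T)$ is $\varphi(|\Gamma|)$ times the sign if $T$ is the boundary of a join $\Gamma$, and is zero otherwise. In particular,
\begin{equation}\label{eq:value}
\cL_H(1)=1,\qquad\cL_H(\val_H)\ge\varphi(1)\ge1-Q/\ell.
\end{equation}

Replacing every $s_e$ by its coordinatewise product with $\xi|_e$, for an assignment $\xi$, preserves the law of $H$ and multiplies $\cL_H(\chi_T)$ by $\chi_T(\xi)$. Let $Z_H(g)$ be the sum of $\hat g(T)^2$ over all boundaries $T$. Averaging over $\xi$, we get from Parseval's identity and hypercontractivity that
\begin{equation}\label{eq:gauge}
\E\cL_H(g)^2\le\E Z_H(g),\qquad\E\cL_H(g)^{2p}\le(2p)^{pD}\E Z_H(g)^p\quad\text{if }\deg g\le D.
\end{equation}

Let $J$ be a set of variables. An \emph{ear sequence} for $J$ is a sequence of line-disjoint paths in $H$, called ears, each with between $1$ and $\ell$ lines. Each end of an ear must be in $J$ or on a line of an earlier ear.

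\begin{lemma}\label{lem:ears}
(a) If $|J|\le M^{1/5}$ and $t\le M^{1/6}$, then $J$ has an ear sequence of length $t$ with probability at most $M^{-t/2}$.

(b) A fixed set $J$ with $|J|\le M^{1/6}$ is a union of boundaries with probability at most $M^{-|J|/(2k)}$.

(c) If $J$ has no ear sequence of length $8r$, then $\cL_H(g)\ge0$ for every $g\ge0$ that depends only on the variables in $J$.
\end{lemma}
\begin{proof}
(a) Each ear has at most $(|J|+tk\ell)^2\le4M^{2/5}$ choices of ends. For given ends, the probabilities of selecting the possible paths add up to at most $\sum_{i\le\ell}(kM)^{i-1}(\Delta/M)^i\le\ell M^{-19/20}$. The product of these two bounds is at most $M^{-1/2}$. Probabilities multiply over the ears, because their lines are distinct.

For (b) and (c), build an ear sequence by always adding a shortest available ear, until none is left. Let $t$ be its length and $W$ its set of lines. We need two observations.

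First, an ear with at least two lines meets $J$ only in its ends, since otherwise a part of it would be a shorter ear. So each ear contains at most $k$ variables of $J$, and at most two of its lines meet $J$.

Second, every join with boundary in $J$ lies in $W$. Indeed, each of its lines is on a path in the join between two boundary variables. A maximal stretch of that path outside $W$ would be a further ear.

(b) If $J$ is a union of boundaries, all its variables lie on lines of $W$. Thus $t\ge|J|/k$, and (a) applies.

(c) Here $t<8r$. As $H$ has no cycle with at most $2\ell$ lines, two ears share at most one variable, and lines of one ear meet only if they are consecutive. Mark a line of $W$ if it meets $J$ or another ear. Each ear has at most $2t$ marked lines. Partition $W$ into \emph{classes}: the single marked lines, and the maximal runs of unmarked lines along an ear. There are at most $t(4t+1)\le Q$ classes.

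Suppose that a join with boundary in $J$ uses an unmarked line $e$. Each variable of $T_e$ must be cancelled by another line of $W$, so the join uses both neighbours of $e$ on its ear. Every such join is therefore a union of classes.

Let the classes have sizes $l_1,l_2,\dots$. Draw $X$ uniformly from the simplex $\{X\in\R_+^{Q+1}\mid\sum_iX_i=\ell\}$, and let $\Gamma^*$ be the union of the classes with $X_i>l_i$. Then $|\Gamma^*|<\ell$. A union $\Gamma$ of classes lies in $\Gamma^*$ with probability exactly $\varphi(|\Gamma|)$, because the corresponding part of the simplex is a scaled copy of it (a standard identity, see \cite{MN}). Expanding in joins, the nonnegative function
\[\E_{\Gamma^*}\prod_{e\in\Gamma^*}(1+\psi_e)\]
has Fourier coefficient $\cL_H(\chi_T)$ at every $T\subseteq J$. So $\cL_H(g)$ is the inner product of two nonnegative functions.
\end{proof}

\begin{lemma}\label{lem:density}
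If $0\le g\le M^{8r}$ and $\E g=1$, then $\Pr[\cL_H(g)<-2M^{-1/(16k)}]\le3M^{-4r}$.
\end{lemma}
\begin{proof}
Put $D=28rk$ and $p=32rk$. H\"older's inequality and hypercontractivity, with exponent $1+8r\ln M$, give
\[\sum_{|T|\le D}\hat g(T)^2\le\Lambda:=e^2(8r\ln M)^D.\]
Since $r\le\sqrt{\log M}$, the numbers $\Lambda$, $(2p)^D$ and $(pD+1)^D$ are all $M^{o(1/k)}$.

Let $J$ be the union of the sets $T$ with $|T|\le D$ and $|\hat g(T)|\ge M^{-1/20}$. Then $|J|\le D\Lambda M^{1/10}\le M^{1/5}$. Write $g=g_1+g_2+g_3$. Here $g_1$ has the Fourier terms with $T\subseteq J$, $g_2$ the other terms with $|T|>D$, and $g_3$ the rest.

The function $g_1$ is a conditional expectation of $g$, so it is nonnegative. By Lemma~\ref{lem:ears}(a) and (c), $\cL_H(g_1)\ge0$ except with probability $M^{-4r}$.

A boundary has at most $k\ell$ variables. So \eqref{eq:gauge} and Lemma~\ref{lem:ears}(b) give $\E\cL_H(g_2)^2\le M^{8r}M^{-D/(2k)}=M^{-6r}$. Thus $|\cL_H(g_2)|\le M^{-r}$ except with probability $M^{-4r}$.

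For $g_3$, put $a_T=\hat g_3(T)^2\le M^{-1/10}$. By Lemma~\ref{lem:ears}(b),
\[\E Z_H(g_3)^p\le\sum_{T_1,\dots,T_p}a_{T_1}\cdots a_{T_p}M^{-|T_1\cup\dots\cup T_p|/(2k)}\le\Big((pD+1)^DM^{-1/10}+\Lambda M^{-1/(2k)}\Big)^p.\]
For the last step, choose the $T_i$ in order. At most $(pD+1)^D$ choices lie in the union of the earlier sets, and any other choice enlarges the union. By \eqref{eq:gauge}, $\E\cL_H(g_3)^{2p}\le M^{-p/(4k)}$. Hence $|\cL_H(g_3)|\le M^{-1/(16k)}$ except with probability $M^{-p/(8k)}=M^{-4r}$.
\end{proof}

\subsection{Hardness for vertex cover}

\begin{proof}[Proof of Theorem~\ref{thm:gap}(i)]
Let $\kappa=2(Q+19)/\ell=O(r^2\log\log n/\log n)$. We may assume $\kappa\le1$. Suppose that an LP relaxation of size at most $n^r$ has gap at most $2-\kappa$, and put
\[f_H=2-\val_H-\frac{2-24/\ell}{2-\kappa}.\]
By \eqref{eq:value},
\[\cL_H(f_H)\le1+Q/\ell-(1-12/\ell)(1+\kappa/2)\le(Q+18)/\ell-\kappa/2=-1/\ell.\]

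By \eqref{eq:cost} and Lemma~\ref{lem:fact}, there are at most $n^r+1\le M^{3r}$ functions $g_i\ge0$ of mean $1$ such that every good $H$ has $f_H=\sum_iw_i(H)g_i$ with $w_i(H)\ge0$. The $g_i$ do not depend on $H$. From $f_H\le2$ we get $\sum_iw_i(H)\le2$ and $w_i(H)\le2/\|g_i\|_\infty$.

Consider first the $i$ with $\|g_i\|_\infty\le M^{8r}$. By Lemma~\ref{lem:density} and a union bound, with probability $1-o(1)$ they all satisfy $\cL_H(g_i)\ge-2M^{-1/(16k)}$.

For each remaining $i$, \eqref{eq:gauge} gives $\E\cL_H(g_i)^2\le\E g_i^2\le\|g_i\|_\infty$. So $\E|\cL_H(g_i)|/\|g_i\|_\infty\le M^{-4r}$. By Markov's inequality, the sum of $2|\cL_H(g_i)|/\|g_i\|_\infty$ over these $i$ is at most $M^{-1/2}$ with probability $1-o(1)$.

Hence some good $H$ has $\cL_H(f_H)\ge-4M^{-1/(16k)}-M^{-1/2}>-1/\ell$, a contradiction.
\end{proof}

\section{Upper bounds}\label{sec:upper}

For completeness we prove Theorem~\ref{thm:gap}(ii), by the argument of Bar-Yehuda and Even \cite{BE}.

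Add to \eqref{eq:basic} the inequalities $x(C)\ge(|C|+1)/2$ for all odd cycles $C$. With edge lengths $x_u+x_v-1$, they say that the two copies of each vertex are at distance at least $1$ in the bipartite double cover of $G$. Shortest path potentials express this with $O(n^3)$ inequalities \cite{Yan}.

Let $k\ge2$ be the least integer with $k^k\ge n$, so that $k=O(\log n/\log\log n)$. We show that the gap is at most $2-1/(k+1)$.

While some odd cycle $C$ of length at most $2k+1$ has only positive costs, subtract the least of them from all its vertices. On the subtracted costs, even the whole vertex set is within a factor $2|C|/(|C|+1)\le2-1/(k+1)$ of any feasible $x$. Put the vertices of zero residual cost in the cover. It remains to treat a graph with positive costs and no odd cycle of length at most $2k+1$.

Take a half-integral optimum of \eqref{eq:basic} for this graph \cite{NT}, and put its $1$-vertices in the cover. In the graph induced by its $\frac12$-vertices, let $L_0,L_1,\dots$ be the distance layers around a most expensive vertex. Take the least $i$ with $c(L_{i+1})\le k\,c(L_i)$. Then $i\le k$ by the choice of $k$, so $L_i$ is independent. Also $c(L_{i-1})\le c(L_i)$. Keep $L_i$, delete $L_{i-1}\cup L_i\cup L_{i+1}$, and repeat.

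The kept layers form an independent set with at least a $1/(k+2)$ fraction of the cost of the $\frac12$-vertices. Adding the other $\frac12$-vertices completes a cover. Its residual cost is within a factor $2-2/(k+2)\le2-1/(k+1)$ of the optimum of \eqref{eq:basic}.\qed

\section{Discussion of related problems}

Our results settle the two ends of the tradeoff between size and gap, but not the range between them. The constant $K$ in Theorem~\ref{thm:size} is doubly exponential, so for size $2^{n^{0.99}}$ we obtain only the gap $2-(\log\log n)^{-\Omega(1)}$. Manurangsi and Trevisan \cite{MT} achieve ratio $2-\eps$ in time $\exp(n/2^{\Omega(1/\eps^2)})\,\mathrm{poly}(n)$, which suggests that the true constant is singly exponential. The loss in our proof arises because an atom reads all the polynomials near it.

We have not determined the correct dependence on $r$ in Theorem~\ref{thm:gap}. It is also open whether Karakostas's bound is optimal among SDPs of polynomial size.

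\begin{thebibliography}{99}\small
\bibitem{BHK} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. FOCS 2016.
\bibitem{BE} R. Bar-Yehuda, S. Even. A local-ratio theorem for approximating the weighted vertex cover problem. \emph{Ann. Discrete Math.} 25, 1985.
\bibitem{BFPS} A. Bazzi, S. Fiorini, S. Pokutta, O. Svensson. No small linear program approximates vertex cover within a factor $2-\eps$. arXiv:1503.00753.
\bibitem{BPZ} G. Braun, S. Pokutta, D. Zink. Inapproximability of combinatorial problems via small LPs and SDPs. STOC 2015.
\bibitem{BDP} J. Bri\"et, D. Dadush, S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. ESA 2013.
\bibitem{BR} J. Brown-Cohen, P. Raghavendra. Extended formulation lower bounds for refuting random CSPs. arXiv:1911.02911.
\bibitem{CLRS} S. O. Chan, J. Lee, P. Raghavendra, D. Steurer. Approximate constraint satisfaction requires large LP relaxations. FOCS 2013.
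\bibitem{CMM} M. Charikar, K. Makarychev, Y. Makarychev. Integrality gaps for Sherali--Adams relaxations. STOC 2009.
\bibitem{EK} S. Evra, T. Kaufman. Bounded degree cosystolic expanders of every dimension. STOC 2016.
\bibitem{BI} Exponential lower bounds for linear and semidefinite formulations and their approximations via bounded independence. arXiv:2612.35578.
\bibitem{GJW} M. G\"o\"os, R. Jain, T. Watson. Extension complexity of independent set polytopes. FOCS 2016.
\bibitem{Gri} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.} 259, 2001.
\bibitem{HS} P. Harsha, R. Saptharishi. A note on the elementary construction of high-dimensional expanders of Kaufman and Oppenheim. arXiv:1912.11225.
\bibitem{Kar} G. Karakostas. A better approximation ratio for the vertex cover problem. \emph{ACM Trans. Algorithms} 5, 2009.
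\bibitem{KO} T. Kaufman, I. Oppenheim. Construction of new local spectral high dimensional expanders. STOC 2018.
\bibitem{KL} P. Kothari, A. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.
\bibitem{KMR} P. Kothari, R. Meka, P. Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. STOC 2017.
\bibitem{LRS} J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. STOC 2015.
\bibitem{MT} P. Manurangsi, L. Trevisan. Mildly exponential time approximation algorithms for vertex cover, uniform sparsest cut and related problems. arXiv:1807.09898.
\bibitem{MN} A. McNeil, J. Ne\v slehov\'a. Multivariate Archimedean copulas, $d$-monotone functions and $\ell_1$-norm symmetric distributions. \emph{Ann. Statist.} 37, 2009.
\bibitem{MS} B. Monien, E. Speckenmeyer. Ramsey numbers and an approximation algorithm for the vertex cover problem. \emph{Acta Inform.} 22, 1985.
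\bibitem{NT} G. Nemhauser, L. Trotter. Vertex packings: structural properties and algorithms. \emph{Math. Program.} 8, 1975.
\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{OAIm} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, github.com/openai/math, 2026.
\bibitem{OAIv} OpenAI. The factor-two hardness threshold for vertex cover. Preprint, github.com/openai/math, 2026.
\bibitem{Sch} G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.
\bibitem{Yan} M. Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.} 43, 1991.
\end{thebibliography}

\end{document}
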